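\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\title{Brace algebras and finite generation of cohomology\\ for connected graded Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Hc}{\operatorname{H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Cotor}{\operatorname{Cotor}}
\newcommand{\bH}{\overline{H}}
\newcommand{\bL}{\overline{\Lambda}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\newenvironment{proof}{\par\noindent{\sc Proof: }}{\hfill$\square$\par\medskip}

\begin{document}
\maketitle

\begin{abstract}
Wilkerson proved that a finite-dimensional cocommutative connected graded Hopf algebra has finitely generated cohomology. We remove the cocommutativity hypothesis. More generally, we prove the finite generation conjecture of Etingof and Ostrik for all Hopf algebras that are both local and connected. In positive characteristic, we also prove finite generation for all finitely generated connected graded Hopf algebras of polynomial growth, and we show that it is stable under central extensions. The main tool is the $p$-th power in the enveloping dendriform bialgebra of a brace algebra.
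\end{abstract}

AMS Classification: 16T05, 16E40, 18M70, 55S12

Keywords: brace algebra, connected Hopf algebra, cohomology, finite generation

\section*{Introduction}

The structure theorems of Milnor and Moore \cite{MM} describe connected graded Hopf algebras under commutativity or cocommutativity hypotheses. Chapoton \cite{Ch} and Ronco \cite{Ro} found a theorem of the same kind without these hypotheses: over any field, connected dendriform bialgebras are equivalent to brace algebras. This article uses their construction to study connected graded Hopf algebras in general, and answers the basic finiteness question about their cohomology.

Etingof and Ostrik \cite{EO} conjectured that, for every finite-dimensional Hopf algebra $H$, the ring $\Hc^*(H,k)$ is finitely generated, and that $\Hc^*(H,M)$ is a finitely generated module over it for every finite-dimensional $M$. This property is the basis of the theory of support varieties. For finite groups it is due to Golod, Venkov and Evens (see \cite{Ev}). Wilkerson \cite{Wi} proved it for cocommutative connected graded Hopf algebras, see also \cite{BS}. Friedlander and Suslin \cite{FS} treated all cocommutative Hopf algebras, and Drupieski \cite{Dr} their super version. Beyond the commutative and cocommutative cases, the results I know of concern particular families. These include pointed Hopf algebras over abelian groups in characteristic zero \cite{AAPW}, doubles of finite group schemes \cite{Ne}, and certain pointed or connected Hopf algebras in characteristic $p$ \cite{ESW,NWW}. To my knowledge, the conjecture was open for connected graded Hopf algebras.

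We prove it for all of them, and more generally for every finite-dimensional Hopf algebra that is local as an algebra and connected as a coalgebra. In characteristic $p>0$, the same conclusion holds for every finitely generated connected graded Hopf algebra of polynomial growth (Theorem \ref{main}). This last statement is false in characteristic zero.

We also prove a result that involves no coproduct. In characteristic $p$, the finiteness condition (Fg) on Hochschild cohomology \cite{EHSST} passes from an algebra to all its flat deformations over $k[z]/(z^n)$ (Theorem \ref{deform}). It follows that the Hopf algebras satisfying the conjecture are closed under central extensions. The conjecture for arbitrary Hopf algebras is not settled here.

The strategy is Wilkerson's. One divides by a central primitive element, transgresses the powers $v^{p^i}$ of a class of the fibre, and uses the ascending chain condition in the base to make one of them survive. For the transgression he uses Steenrod operations and Kudo's theorem (see \cite{May}), and this is where cocommutativity is needed. Our point is that one operation is enough, and that it exists for every Hopf algebra. Cochains form a brace algebra, which is the space of primitive elements of its enveloping bialgebra, and the $p$-th power of a primitive element is primitive. The operation itself is known: it is F. Cohen's top operation for the little discs operad \cite{Co}, written in terms of braces by Tourtchine \cite{To}.

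\vspace{0.3cm}

The article is organized as follows.

Section 1 recalls the brace structure on cochains and the two finiteness conditions.

Section 2 proves a transgression formula at the level of cochains, and derives from it a criterion for lifting cohomology classes.

Section 3 applies this criterion to the quotient of a Hopf algebra by a central primitive element. Section 4 applies it to deformations of associative algebras.

Section 5 constructs central primitive elements and central series.

Section 6 contains the main theorem and some consequences.

\section{Reminders on brace algebras and cochains}

Unless stated otherwise, $k$ is a field of characteristic $p>0$. Vector spaces are $\ZZ/2$-graded and the Koszul sign rule applies. In particular, commutators and central elements are understood with signs. Ordinary Hopf algebras are the purely even ones. If $p=2$, algebras are taken to be purely even, and the parity conditions on cochains are void.

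The augmentation ideal of a Hopf algebra $H$ is written $H^+$. We call $H$ \emph{connected} if its coradical is $k$, and \emph{local} if it is finite-dimensional and $H^+$ is nilpotent. A \emph{connected graded} Hopf algebra is $H=\bigoplus_{n\geq0}H_n$ with $H_0=k$, where $H_n$ has the parity of $n$ if $p$ is odd. Graded Hopf algebras without signs are included, by doubling the degrees. A finite-dimensional connected graded Hopf algebra is local and connected.

\subsection{Cochain algebras}

Let $\Lambda$ be an associative algebra, and $C^n(\Lambda,\Lambda)$ its space of normalized Hochschild cochains of arity $n$. The \emph{parity of a cochain} is the sum of its arity and of its parity as a linear map. Cochains carry the differential $d$, the cup product, written by juxtaposition, and the braces $f\{g_1,\dots,g_m\}$. The last expression is the signed sum of the ways of inserting $g_1,\dots,g_m$, in this order, into distinct arguments of $f$.

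\begin{defi}
A cochain algebra is a subspace $C$ of $\bigoplus_{n\geq1}C^n(\Lambda,\Lambda)$, for some $\Lambda$, which is spanned by homogeneous elements and stable under $d$, the cup product and the braces. A morphism of cochain algebras is a linear map preserving arity, parity and these operations.
\end{defi}

Let $sC$ be the suspension of $C$, in which $sf$ has the parity opposite to that of $f$ and degree one less than the arity of $f$. It is a brace algebra. By \cite{Ch,Ro}, the tensor coalgebra $\BB C=T^c(sC)$ is its enveloping dendriform bialgebra. We need only the associative product $*$ of this bialgebra. It is the unital morphism of coalgebras whose component in $sC$ sends $[x_1|\cdots|x_m]\otimes[y_1|\cdots|y_n]$, for $m,n\geq1$, to $x_1\{y_1,\dots,y_n\}$ if $m=1$ and to $0$ if $m>1$. Its compatibility with the differential is due to Getzler and Jones \cite{GJ} and to Gerstenhaber and Voronov \cite{GV}:

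\begin{prop}\label{bar}
With the product $*$, the deconcatenation coproduct and the bar differential of the d.g. algebra $C$, the space $\BB C$ is a d.g. bialgebra, functorial in $C$. Its primitive elements form $sC$.
\end{prop}

\subsection{Cochains of a Hopf algebra}

Let $H$ be a Hopf algebra. Write $C(H)$ for the space of multilinear forms $H^{\otimes n}\to k$, $n\geq1$, that vanish when an argument is $1$. With the usual differential and cup product, $k\oplus C(H)$ computes $\Hc^*(H,k)$. The map
\[
f\longmapsto\Big(h_1\otimes\dots\otimes h_n\mapsto\sum\pm\, h_{1(1)}\cdots h_{n(1)}\,f(h_{1(2)},\dots,h_{n(2)})\Big)
\]
identifies $C(H)$ with a cochain algebra over $\Lambda=H$. Indeed, inserting $g$, of arity $n$, in the $i$-th argument of $f$ corresponds to the form
\[
\sum\pm\, f(\dots,h_{i-1},\,h_{i(1)}\cdots h_{i+n-1\,(1)},\,h_{i+n},\dots)\;g(h_{i(2)},\dots,h_{i+n-1\,(2)}).
\]
This formula shows that a morphism of Hopf algebras $H\to H'$ induces a morphism of cochain algebras $C(H')\to C(H)$. See \cite{Ka} for the dual description on the cobar construction.

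\subsection{Finiteness conditions}

The rings $\Hc^*(H,k)$ and $\HH^*(\Lambda)$ are commutative up to signs. Such a ring, if finite-dimensional in degree zero, is noetherian if and only if it is finitely generated. From now on, \emph{finite} means finitely generated as a module.

\begin{defi}
A Hopf algebra $H$ satisfies {\rm(F)} if $\Hc^*(H,k)$ is a finitely generated algebra and $\Hc^*(H,M)$ is finite over it for every finite-dimensional module $M$.

A finite-dimensional algebra $\Lambda$ satisfies {\rm(Fg)} if $\HH^*(\Lambda)$ is a finitely generated algebra and $\HH^*(\Lambda,M)$ is finite over it for every finite-dimensional bimodule $M$.
\end{defi}

By truncation, both conditions extend to complexes $M$ with finite-dimensional total cohomology. We shall also use the graded Nakayama lemma in the following form. If $N$ is a graded module over a graded ring $A$, bounded below, and if $N/yN$ is finite for a central element $y$ of positive degree, then $N$ is finite.

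\section{A transgression formula}

In this section we show that, in a cochain algebra, the $p$-th power of a transgressive even class is transgressive.

\vspace{0.3cm}

Let $C$ be a cochain algebra and $w\in C$ an odd cochain. Then $sw$ is an even primitive element of $\BB C$, so its $p$-th power is primitive too. Define $\xi(w)\in C$ by
\begin{equation}
s\,\xi(w)=(sw)^{*p}.
\end{equation}
The cochain $\xi(w)$ is an integral linear combination of iterated braces in $p$ copies of $w$. In particular, it belongs to every cochain subalgebra containing $w$.

\subsection{A universal computation}

Let $T$ be the d.g. bialgebra freely generated, as an algebra, by an odd primitive element $a$ and an even primitive element $b$, with $da=b$. Its cobar construction $\Omega T$ is the free algebra on symbols $\langle t\rangle$, linear in $t\in T^+$, of parity opposite to that of $t$. The differential is $d=d'+d''$, where $d'$ comes from the differential of $T$ and $d''$ from the reduced coproduct.

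A monomial $\langle t_1\rangle\cdots\langle t_\ell\rangle$, where the $t_i$ are words in $a$ and $b$, has a length $\ell$, a total number of letters, and a number $j$ of letters $b$. Both $d'$ and $d''$ preserve the number of letters. The first raises $j$ by one and the second raises $\ell$ by one.

\begin{lemm}\label{universal}
There is a linear combination $X$ of monomials with $p$ letters and $j+\ell=p$, and a scalar $\lambda\neq0$, such that
\[
dX=\lambda\langle b^p\rangle,\qquad X=\langle a\rangle^p+(\text{monomials containing }b).
\]
\end{lemm}

\begin{proof}
We work in the finite-dimensional subcomplex spanned by the monomials with $p$ letters. The complex $T^+$ is a sum of tensor powers of the acyclic complex $ka\oplus kb$. Hence our subcomplex is acyclic for $d'$, and therefore for $d$.

The element $b^p$ is a primitive cycle of $T$, so $\langle b^p\rangle$ is a cycle, with $j+\ell=p+1$. Thus $\langle b^p\rangle=dX$ for some $X$ with $j+\ell=p$. The only such monomial with $j=0$ is $\langle a\rangle^p$. It remains to show that its coefficient in $X$ is nonzero.

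Pass to the quotient d.g. bialgebra $\overline T=k[a]/(a^2)\otimes k[b]$, and let $\overline X\in\Omega\overline T$ be the image of $X$. We still have $d\overline X=\langle b^p\rangle\neq0$. By the K\"unneth formula, the cohomology of $\Omega\overline T$ for $d''$ alone is
\[
k[\langle a\rangle]\otimes\Cotor^{k[b]}(k,k).
\]
The subcoalgebra of $k[b]$ spanned by $1,b,\dots,b^{p-1}$ is dual to $k[t]/(t^p)$. So the part of the second factor with $j<p$ is spanned by $1$ and $\langle b\rangle$. Consequently, with $p$ letters and $1\leq j\leq p-1$, the only $d''$-cohomology is spanned by $\langle a\rangle^{p-1}\langle b\rangle$, for which $j+\ell=p+1$. There is none with $j+\ell=p$.

Suppose that the coefficient of $\langle a\rangle^p$ vanishes. Let $\overline X_j$ be the nonzero component of $\overline X$ with the smallest $j$. Then $1\leq j\leq p-1$. The component of $d\overline X$ with $j$ letters $b$ is $d''\overline X_j$, and it vanishes because $j<p$. Hence $\overline X_j=d''Y$, with $Y$ having $j$ letters $b$. Replacing $\overline X$ by $\overline X-dY$ increases the smallest $j$ and does not change $d\overline X$. After finitely many steps we get $\overline X=0$, which contradicts $d\overline X\neq0$.
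\end{proof}

\subsection{Transgression and lifting}

\begin{prop}\label{kudo}
Let $r:C\to C''$ be a morphism of cochain algebras. Let $x\in C$ be an even cochain of arity $n$ such that $r(dx)=0$. Then there is an even cochain $x_1\in C$ of arity $pn$ such that
\[
r(x_1)=r(x)^p\qquad\text{and}\qquad dx_1\in k\,\xi(dx).
\]
\end{prop}

\begin{proof}
By Proposition \ref{bar}, the assignment $a\mapsto sx$, $b\mapsto d(sx)=-s\,dx$ defines a morphism of d.g. bialgebras $T\to\BB C$. Apply the cobar construction, and compose with the counit $\Omega\BB C\to k\oplus C$ of the bar-cobar adjunction. This gives a morphism of d.g. algebras
\[
\theta:\Omega T\to k\oplus C,\qquad\theta\langle a\rangle=\pm x,\qquad\theta\langle b^p\rangle=\pm\xi(dx).
\]
The construction is natural in $(C,x)$. Since $r(dx)=0$, the composite $r\theta$ kills every monomial containing $b$.

With $X$ as in Lemma \ref{universal}, a suitable choice of sign in $x_1=\pm\theta(X)$ gives the two required relations. A monomial of $X$ has parity $(p-j)+\ell=2\ell$, and its image has arity $p(n-1)+j+\ell=pn$.
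\end{proof}

The next statement is Wilkerson's chain argument, carried out on cochains.

\begin{prop}\label{lift}
Let $r:C\to C''$ be a morphism of cochain algebras, and $C'\subset\ker r$ a cochain subalgebra. Assume that $C'$ is the part of positive arity of a d.g. algebra whose cohomology is noetherian. Let $x\in C$ be an even cochain, homogeneous for the arity, with $dx\in C'$. Then there are a power $q$ of $p$ and a cocycle $y\in C$ such that $r(y)=r(x)^q$.
\end{prop}

\begin{proof}
Let $n$ be the arity of $x_0=x$. Iterating Proposition \ref{kudo}, we obtain even cochains $x_i$ of arity $np^i$ with
\[
r(x_i)=r(x)^{p^i},\qquad w_i:=dx_i\in C'.
\]
The $w_i$ are odd cocycles of $C'$. The left ideal generated by their classes is finitely generated, so for some $m$ we have
\[
w_m=\sum_{i<m}c_iw_i+dc.
\]
Here we may take the $c_i$ to be even cocycles of arity $n(p^m-p^i)>0$, and $c$ to be an even cochain of arity $np^m$. All of them then lie in $C'$. The cochain
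\[
y=x_m-\sum_{i<m}c_ix_i-c
\]
is a cocycle, and $r(y)=r(x_m)=r(x)^{p^m}$.
\end{proof}

\section{Quotients by a central element}

This section provides the cochains to which Proposition \ref{lift} applies. We then deduce that (F) passes from the quotient of a Hopf algebra by a central primitive element to the Hopf algebra itself.

\subsection{An obstruction cochain}

\begin{lemm}\label{obstruction}
Let $\Lambda$ be an algebra which is free over a central subalgebra $Z=k[z]/(z^n)$, with $z$ even and $n\geq2$. There is an even cochain $c\in C^2(\Lambda,\Lambda)$ such that $dc$ is $Z$-trilinear and, for $0\leq i,j<n$,
\begin{equation}\label{period}
c(z^i,z^j)=z^{i+j-n}\ \text{ if }i+j\geq n,\qquad c(z^i,z^j)=0\ \text{ otherwise}.
\end{equation}
\end{lemm}

\begin{proof}
Put $\bL=\Lambda/z\Lambda$. An even linear section of $\Lambda\to\bL$ preserving $1$ identifies the $Z$-module $\Lambda$ with $\bL[z]/(z^n)$. The product becomes $\sum_{i<n}z^i\mu_i$, with $\mu_i:\bL\otimes\bL\to\bL$. The same formula defines a unital $k[z]$-bilinear product $\star$ on $\bL[z]/(z^{2n})$, which need not be associative.

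View the elements of $\Lambda$ as polynomials of degree less than $n$, and define $c$ by
\[
\alpha\star\beta=\alpha\beta+z^nc(\alpha,\beta).
\]
This cochain is normalized and satisfies (\ref{period}). The associator of $\star$ is $k[z]$-trilinear and vanishes modulo $z^n$. It is therefore of the form $z^n\omega$, for a $Z$-trilinear map $\omega:\Lambda^{\otimes3}\to\Lambda$. Expanding it gives
\[
\omega(\alpha,\beta,\gamma)=c(\alpha\beta,\gamma)+c(\alpha,\beta)\gamma-c(\alpha,\beta\gamma)-\alpha\,c(\beta,\gamma),
\]
that is, $\omega=\pm dc$.
\end{proof}

Formula (\ref{period}) is the cocycle of the extension $k[z]/(z^{2n})\to Z$. Its class in $\HH^2(Z)$ is the periodicity class. Multiplication by it is bijective on $\HH^i(Z,M)$ for all $i\geq1$ and all bimodules $M$.

\subsection{Elementary extensions of Hopf algebras}

\begin{defi}
A central primitive element $z$ of a Hopf algebra $H$ is elementary if $H$ is free over the subalgebra $Z$ that it generates, and one of the following holds:
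\begin{itemize}
\item $z$ is even and $Z=k[z]$;
\item $z$ is even and $Z=k[z]/(z^p)$;
\item $z$ is odd and $Z=k[z]/(z^2)$.
\end{itemize}
\end{defi}

For such a $z$, the algebra $Z$ is a Hopf subalgebra, and $\bH=H/zH$ is a quotient Hopf algebra. We identify $C(\bH)$ with the subspace of $C(H)$ consisting of the forms that vanish when an argument is in $zH$. It is killed by the restriction $r:C(H)\to C(Z)$.

In the last two cases, let $v$ be a generator of $\Hc^2(Z,k)$ and of $\Hc^1(Z,k)$ respectively. Multiplication by $v$ is bijective on $\Hc^i(Z,M)$ for all $i\geq1$ and all $M$.

\begin{lemm}\label{transgressive}
In these two cases, there is an even cochain $x\in C(H)$ such that $dx\in C(\bH)$ and $r(x)$ represents a nonzero multiple of $v$.
\end{lemm}

\begin{proof}
If $z$ is even, take $x=\eps\circ c$, where $\eps$ is the counit and $c$ is given by Lemma \ref{obstruction}. Then $dx=\eps\circ dc$ vanishes when an argument is in $zH$, because $dc$ is $Z$-trilinear. By (\ref{period}), $r(x)$ represents a generator of $\Hc^2(Z,k)$.

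If $z$ is odd, choose an even section $\sigma$ of $H\to\bH$ with $\sigma(1)=1$. Then $H=\sigma(\bH)\oplus z\sigma(\bH)$. Define
\[
x\big(\sigma(\alpha)+z\sigma(\beta)\big)=\eps(\beta).
\]
This is an odd linear form of arity one, hence an even cochain, and $x(z)=1$. For $g,h\in H^+$ we have $dx(g,h)=\pm x(gh)$. If $g$ or $h$ is in $zH$, then $gh\in zH^+$, on which $x$ vanishes. So $dx\in C(\bH)$.
\end{proof}

\begin{prop}\label{ascent}
Let $z$ be an elementary element of a Hopf algebra $H$. If $\bH=H/zH$ satisfies {\rm(F)}, then so does $H$.
\end{prop}

\begin{proof}
Since $H$ is free over $Z$, every complex $X$ of $H$-modules satisfies $\RHom_H(\bH,X)\simeq\RHom_Z(k,X)$. Adjunction gives an isomorphism of $\Hc^*(\bH,k)$-modules
\[
\Hc^*(H,X)\simeq\Hc^*\big(\bH,\RHom_H(\bH,X)\big).
\]
Hence:
\begin{equation}\label{finiteZ}
\text{if }\dim\Hc^*(Z,X)<\infty,\text{ then }\Hc^*(H,X)\text{ is finite over }\Hc^*(\bH,k).
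\end{equation}
If $Z=k[z]$, this applies to every finite-dimensional module, and we are done.

In the other two cases, apply Proposition \ref{lift} to $C'=C(\bH)$ and to the cochain of Lemma \ref{transgressive}. We obtain a class $y\in\Hc^N(H,k)$, with $N>0$, that restricts to a power of $v$. After squaring it, we may assume that $N$ is even and that $y$ is even as a linear map. Then $y$ is central. Let $A\subset\Hc^*(H,k)$ be the subalgebra generated by $y$ and the image of $\Hc^*(\bH,k)$. It is finitely generated.

Let $M$ be a finite-dimensional $H$-module, and $X$ the cone of $y\otimes M:M\to M[N]$. This morphism induces multiplication by $y$ on $\Hc^*(H,M)$, and multiplication by a power of $v$ on $\Hc^*(Z,M)$. The latter is bijective in positive degrees, so $\Hc^*(Z,X)$ is finite-dimensional. By (\ref{finiteZ}), $\Hc^*(H,X)$ is finite over the noetherian ring $\Hc^*(\bH,k)$.

The long exact sequence embeds $\Hc^*(H,M)/y\Hc^*(H,M)$ in $\Hc^*(H,X)$, up to a shift. By Nakayama's lemma, $\Hc^*(H,M)$ is finite over $A$. The case $M=k$ shows that $\Hc^*(H,k)$ is a finitely generated algebra.
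\end{proof}

\section{Infinitesimal deformations of algebras}

The previous argument does not really depend on the coproduct. Here we carry it out with Hochschild cochains. In this section, algebras are finite-dimensional and purely even. The results are not used in the proof of Theorem \ref{main}.

\vspace{0.3cm}

Let $\Lambda$ be free over a central subalgebra $Z=k[z]/(z^n)$, and put $\bL=\Lambda/z\Lambda$. Let $E=\Lambda\otimes_Z\Lambda^{\rm op}$. For an $E$-module $M$, the normalized $Z$-multilinear cochains with values in $M$ compute
\[
\HH^*_Z(\Lambda,M)=\Ext^*_E(\Lambda,M).
\]
Put $R=\HH^*_Z(\Lambda,\Lambda)$. Let $C_Z$ be the cochain algebra of normalized $Z$-multilinear cochains of positive arity with values in $\Lambda$.

\begin{lemm}\label{relative}
If $\bL$ satisfies {\rm(Fg)}, then $R$ is a finitely generated algebra, and $\HH^*_Z(\Lambda,M)$ is finite over $R$ for every finite-dimensional $E$-module $M$.
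\end{lemm}

\begin{proof}
Reduction modulo $z$ is a morphism from $C_Z$ onto the cochains of positive arity of $\bL$, with kernel $zC_Z$. Let $\overline x$ be a cocycle of $\bL$ of positive even arity, and $x\in C_Z$ a lift. Then $dx\in zC_Z$.

Braces are $Z$-multilinear, so $\xi(z^jC_Z)\subset z^{pj}C_Z$. Iterating Proposition \ref{kudo} therefore gives lifts $x_i$ of $\overline x^{\,p^i}$ with $dx_i\in z^{p^i}C_Z$. For $p^i\geq n$, the lift $x_i$ is a cocycle.

The ring $\HH^*(\bL)$ is finite over a subalgebra generated by finitely many classes of positive even degree, and a power of each of them lifts to $R$. These lifts generate a commutative noetherian subalgebra $R_0\subset R$, over which $\HH^*(\bL)$ is finite.

If $zM=0$, then $\HH^*_Z(\Lambda,M)=\HH^*(\bL,M)$ is finite over $R_0$. The filtration by the submodules $z^iM$ extends this to all $M$, and in particular to $M=\Lambda$.
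\end{proof}

\begin{theo}\label{deform}
Let $\Lambda$ be a finite-dimensional algebra over a field of positive characteristic, free over a central subalgebra
\[
k[z_1,\dots,z_m]/(z_1^{n_1},\dots,z_m^{n_m}).
\]
If $\Lambda/(z_1,\dots,z_m)$ satisfies {\rm(Fg)}, then so does $\Lambda$.
\end{theo}

\begin{proof}
By induction we may assume that $m=1$, and use the notation above with $n\geq2$.

Let $C$ be the space of normalized cochains $f$ of $\Lambda$, of positive arity, such that $f(Z,\dots,Z)\subset Z$. It is a cochain algebra, and restriction is a morphism $r$ from $C$ to the cochains of $Z$. A normalized $Z$-multilinear cochain vanishes when an argument is in $Z$, so $C_Z\subset\ker r$.

The cochain $c$ of Lemma \ref{obstruction} lies in $C$, and $dc\in C_Z$. By Lemma \ref{relative}, Proposition \ref{lift} applies with $C'=C_Z$. It gives a class $y\in\HH^{2q}(\Lambda)$, represented by a cocycle whose restriction to $Z$ is the $q$-th power of the periodicity cocycle.

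Write $\Lambda^e=\Lambda\otimes\Lambda^{\rm op}$ and $Z^e=Z\otimes Z$. Let $M$ be a finite-dimensional bimodule, and $X$ the cone of $y\otimes_\Lambda M:M\to M[2q]$. On $\HH^*(Z,M)$, this morphism induces the cup product with the restriction of $y$, which is bijective in positive degrees. So $\HH^*(Z,X)$ is finite-dimensional.

Now $\Lambda^e$ is free over $Z^e$ and $E=\Lambda^e\otimes_{Z^e}Z$. Hence the complex of $E$-modules
\[
Y=\RHom_{\Lambda^e}(E,X)\simeq\RHom_{Z^e}(Z,X)
\]
has finite-dimensional total cohomology. By adjunction and Lemma \ref{relative}, the $R$-module $\HH^*(\Lambda,X)\simeq\Ext^*_E(\Lambda,Y)$ is finite. It contains $\HH^*(\Lambda,M)/y\HH^*(\Lambda,M)$, up to a shift. By Nakayama's lemma, $\HH^*(\Lambda,M)$ is finite over the subalgebra generated by $y$ and the image of $R$. Taking $M=\Lambda$ completes the proof.
\end{proof}

\begin{coro}\label{central}
Let $H$ be a finite-dimensional Hopf algebra over a field of positive characteristic, and $Z$ a central Hopf subalgebra. If $\bH=H/Z^+H$ satisfies {\rm(F)}, then so does $H$.
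\end{coro}

\begin{proof}
Condition (F) is insensitive to extension of scalars, so we may assume that $k$ is algebraically closed. Let $e\in Z$ be the primitive idempotent with $\eps(e)=1$. Then $eZ$ is a truncated polynomial algebra \cite[14.4]{Wa}, and $eH$ is free over it by the Nichols--Zoeller theorem \cite{NZ}. The quotient of $eH$ by the maximal ideal of $eZ$ is $\bH$.

The algebra $\bH$ satisfies (Fg), because $\HH^*(\bH,M)$ is the cohomology of $\bH$ with coefficients in the adjoint module of $M$. By Theorem \ref{deform}, $eH$ satisfies (Fg).

For a finite-dimensional $H$-module $M$, we have $\Hc^*(H,M)=\HH^*(eH,eM)$, where the right action on $eM$ is through $\eps$. This is finite over $\HH^*(eH)$, which acts through its homomorphism to $\Hc^*(H,k)$. Condition (F) follows.
\end{proof}

\section{Central primitive elements}

We now show that the Hopf algebras considered in the introduction can be reduced to $k$ by successive quotients by elementary elements.

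\begin{defi}
A Hopf algebra $H$ has a finite central series if there is a sequence of quotients $H=H^0\to H^1\to\dots\to H^m=k$ in which $H^{i+1}=H^i/z_iH^i$, for an elementary element $z_i$ of $H^i$. In the graded case, the $z_i$ are required to be homogeneous.
\end{defi}

Applying Proposition \ref{ascent} at each step gives the following.

\begin{prop}\label{series}
A Hopf algebra with a finite central series satisfies {\rm(F)}.
\end{prop}

\subsection{Lemmas}

For $h\in H^+$, write $\overline\Delta h=\Delta h-h\otimes1-1\otimes h$. Let $\overline\Delta{}^{(m)}:H^+\to(H^+)^{\otimes m}$ be the iterated reduced coproduct. It kills a product of fewer than $m$ primitive elements. It sends a product of $m$ primitive elements to their symmetrized tensor product, with Koszul signs.

\begin{lemm}\label{commutator}
Let $z\in H$ be primitive and $h\in H^+$. Suppose that $\overline\Delta h\in U\otimes U$, where $U$ is a subspace commuting with $z$. Then $[z,h]$ is primitive.
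\end{lemm}

\begin{proof}
We have $\Delta[z,h]=[z\otimes1+1\otimes z,\Delta h]$, and $z\otimes1+1\otimes z$ commutes with $\overline\Delta h$.
\end{proof}

\begin{lemm}\label{elementary}
Let $H$ be local or connected graded. Let $z\neq0$ be a central primitive element, homogeneous for the parity, and for the degree in the graded case. Then one of the elements $z^{p^i}$, $i\geq0$, is elementary.
\end{lemm}

\begin{proof}
If $z$ is odd, then $2z^2=[z,z]=0$. If $z$ is even and not nilpotent, then $H$ is graded and $z$ generates a polynomial algebra. If $z$ is even and nilpotent, replace it by the last nonzero $z^{p^i}$, which is again central and primitive. Then $z^p=0$, while $z^{p-1}\neq0$ because $\overline\Delta{}^{(m)}(z^m)=m!\,z^{\otimes m}$.

Freeness over the Hopf subalgebra $Z$ generated by $z$ is \cite[Theorem 4.4]{MM} in the graded case. In the local case it follows from \cite{NZ}. If $H$ is not purely even, one applies \cite{NZ} to the smash products of $Z$ and $H$ with the parity group. This shows that $H$ is projective over the local algebra $Z$, hence free.
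\end{proof}

\subsection{The local case}

\begin{prop}\label{local}
A local and connected Hopf algebra $H$ has a finite central series.
\end{prop}

\begin{proof}
Suppose that $H\neq k$. Since $H$ is connected, it has nonzero primitive elements. Since $H^+$ is nilpotent, there is a largest $d$ such that $(H^+)^d$ contains a nonzero primitive element. Let $z$ be such an element, homogeneous for the parity.

We show by induction on $n$ that $z$ commutes with the $n$-th term of the coradical filtration. For $n=0$ this is clear. If $h\in H^+$ lies in the $n$-th term, the induction hypothesis and Lemma \ref{commutator} show that $[z,h]$ is primitive. It lies in $(H^+)^{d+1}$, so it is zero.

Thus $z$ is central, and Lemma \ref{elementary} gives an elementary element. The quotient by it is local and connected, of smaller dimension. We conclude by induction on $\dim H$.
\end{proof}

\subsection{The case of slow growth}

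For a finitely generated connected graded Hopf algebra $H$, consider the condition
\begin{equation}\label{growth}
\liminf_{n\to\infty}\frac{\log\dim H_{\leq n}}{\sqrt n}=0.
\end{equation}
It holds if $H$ has polynomial growth, and it passes to quotients. The counting argument below is modelled on those used for groups and restricted Lie algebras \cite{Gr} and for cocommutative Hopf algebras \cite{FHT}.

\begin{lemm}\label{gap}
If $H\neq k$ satisfies {\rm(\ref{growth})}, it contains a nonzero homogeneous central primitive element.
\end{lemm}

\begin{proof}
Let $H$ be generated in degrees at most $d$. We claim that there is a nonzero primitive element $z$, of some degree $m$, such that there is no nonzero primitive element in degrees $m+1,\dots,m+d$.

Suppose not. The lowest nonzero component of $H^+$ consists of primitive elements and has degree at most $d$. So we can find nonzero primitive elements $z_1,z_2,\dots$ of strictly increasing degrees, with $\deg z_i\leq id$. The products $z_{i_1}\cdots z_{i_t}$ with $i_1<\dots<i_t\leq N$ are linearly independent. Indeed, take a nontrivial relation among them, whose longest products have $t$ factors. Applying $\overline\Delta{}^{(t)}$ gives a nontrivial relation among symmetrized tensors of distinct sets of independent vectors, which is impossible. Hence $\dim H_{\leq dN^2}\geq2^N$ for all $N$, contradicting (\ref{growth}).

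Let $z$ be as claimed, and let $h$ be homogeneous with $1\leq\deg h\leq d$. By induction on $\deg h$ and Lemma \ref{commutator}, $[z,h]$ is primitive. Its degree lies between $m+1$ and $m+d$, so it vanishes. Therefore $z$ commutes with the generators of $H$.
\end{proof}

\begin{prop}\label{slow}
A finitely generated connected graded Hopf algebra $H$ satisfying {\rm(\ref{growth})} has a finite central series.
\end{prop}

\begin{proof}
Let $\mathcal F$ be the set of graded Hopf ideals $I$ such that $H/I$ has no finite central series. We must show that $\mathcal F$ is empty. Suppose that it is not.

Let $I$ be the union of a nonempty chain in $\mathcal F$, and assume that $H/I$ has a finite central series. By Proposition \ref{series}, $\Hc^2(H/I,k)$ is finite-dimensional, so the connected graded algebra $H/I$ is finitely presented. As $H$ is finitely generated, $I$ is then a finitely generated ideal. It is therefore a member of the chain, a contradiction. So $I\in\mathcal F$.

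By Zorn's lemma, $\mathcal F$ has a maximal element $I$, and $H/I\neq k$. By Lemmas \ref{gap} and \ref{elementary}, $H/I$ has a homogeneous elementary element. By maximality, the quotient by this element has a finite central series. Then $H/I$ has one too, a contradiction.
\end{proof}

\section{Finite generation of cohomology}

Propositions \ref{series}, \ref{local} and \ref{slow} together give the main result.

\begin{theo}\label{main}
Let $k$ be a field of positive characteristic, and $H$ a Hopf algebra of one of the following two kinds:
\begin{enumerate}
\item $H$ is finite-dimensional, local and connected, for instance finite-dimensional and connected graded;
\item $H$ is connected graded, finitely generated, and of polynomial growth, or more generally satisfies {\rm(\ref{growth})}.
\end{enumerate}
Then $\Hc^*(H,k)$ is a finitely generated algebra, and $\Hc^*(H,M)$ is a finitely generated module over it for every finite-dimensional $H$-module $M$.
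\end{theo}

In the second case, the central series also shows that the Hilbert series of $H$ is a finite product of factors $1/(1-t^m)$, $(1-t^{pm})/(1-t^m)$ and $1+t^m$. Thus (\ref{growth}) forces polynomial growth.

\subsection{Characteristic zero}

The first case of Theorem \ref{main} also holds in characteristic zero, for an elementary reason. There, a finite-dimensional Hopf algebra has no nonzero even primitive element, so its primitive elements generate an exterior algebra. Let $H$ be local and connected. The graded Hopf algebra associated with the powers of $(H^*)^+$ is primitively generated, so it is the exterior algebra on $(H^*)^+/((H^*)^+)^2$. This space is dual to the space $P$ of primitive elements of $H$. Hence $\dim H=2^{\dim P}$, and $H$ is the exterior algebra on $P$, which satisfies (F). The conjecture of Etingof and Ostrik therefore holds for local connected Hopf algebras over every field.

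The second case fails in characteristic zero, and so does Proposition \ref{ascent}. Let $L$ be the graded Lie algebra with basis $Y,X,Y'$ in degrees $1,2,3$, whose only nonzero bracket is $[X,Y]=Y'$. Its Chevalley--Eilenberg algebra has an exterior generator $x$ and polynomial generators $y,y'$, with $dy'=\pm xy$ and $dx=dy=0$. So
\[
\Hc^*(U(L),k)=k[y]\oplus x\,k[y'].
\]
The classes $xy'^m$ are all indecomposable, and this ring is not finitely generated.

\subsection{Smash products and doubles}

\begin{coro}
Let a finite group $\Gamma$, of any order, act on a local and connected Hopf algebra $H$ by Hopf automorphisms. Then $H\rtimes\Gamma$ satisfies {\rm(F)}.
\end{coro}

\begin{proof}
Let $S$ be a Sylow $p$-subgroup of $\Gamma$. In the proof of Proposition \ref{local}, the primitive elements of $(H^+)^d$ of a given parity form an $S$-module. So $z$ can be chosen $S$-invariant, and its powers are then central in $H\rtimes S$. By Proposition \ref{ascent} and induction on $\dim H$, condition (F) for $H\rtimes S$ follows from (F) for $kS$, which is known \cite{Ev}.

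We pass to $\Gamma$ by the usual transfer argument. Let $N$ be a submodule of $\Hc^*(H\rtimes\Gamma,M)$. Let $N'$ be the $\Hc^*(H\rtimes S,k)$-module generated by the restriction of $N$. Since $[\Gamma:S]$ is invertible in $k$, Frobenius reciprocity shows that the transfer maps $N'$ onto $N$. Hence $\Hc^*(H\rtimes\Gamma,M)$ is a noetherian module for every finite-dimensional $M$, including $M=k$.
\end{proof}

\begin{coro}
Let $H$ be a finite-dimensional, purely even, connected graded Hopf algebra. Then its Drinfeld double $D(H)$ satisfies {\rm(F)}. So does every finite-dimensional Hopf algebra whose category of modules is Morita equivalent to that of $H$ as a tensor category, and in particular every cocycle deformation of $H$.
\end{coro}

\begin{proof}
As a coalgebra, $D=D(H)$ is a tensor product of two connected coalgebras, so it is connected. As an algebra it is $\ZZ$-graded, with $H^+$ in positive degrees and $(H^*)^+$ in negative degrees.

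Every simple $D$-module can be graded \cite{GG}. A nonzero vector of top degree is killed by $H^+$, so the module is a graded quotient of a shift of $D/DH^+\simeq H^*$. This last module is generated by its one-dimensional top component, so it has a unique maximal graded submodule. It maps onto the trivial module. Thus $k$ is the only simple $D$-module, $D$ is local, and Theorem \ref{main} applies.

For the second assertion, Morita equivalent tensor categories have equivalent Drinfeld centres, and (F) passes from the centre of a finite tensor category to the category itself \cite{NP}.
\end{proof}

\end{document}
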